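\documentclass[12pt,a4paper,abstracton]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\IF}{\mathbb{F}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{A group with no coarse embedding into a finite-dimensional CAT(0) space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a finitely generated group which does not embed coarsely into any complete $\CAT(0)$ space of finite dimension. The space may be arbitrarily singular and need not be locally compact.
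\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a Hadamard space and let $\Lambda_r$ be the additive group of $r\times r$ matrices over $\IF_2$. We write $\gamma_X(r)$ for the least $\gamma\ge 1$ such that every map $F\colon\Lambda_r\to X$ satisfies
\begin{equation}\label{eqPoincare}
\E_{x,y\in\Lambda_r}\, d\big(F(x),F(y)\big)^2\le\gamma\cdot\E_{x\in\Lambda_r}\E_{u,u'\in\IF_2^r}\, d\big(F(x),F(x+u\otimes u')\big)^2 ,
\end{equation}
where $\E$ denotes the uniform average. Our other terms are defined after the two theorems.

\paragraph{Main Theorem I (finite-dimensional targets)}
\emph{There is a finitely generated group $G$ which admits no coarse embedding into a finite-dimensional Hadamard space.}

\emph{Moreover, $G$ admits no coarse embedding into the $\ell^2$-product of a Hilbert space and a family of Hadamard spaces of uniformly bounded dimension.}

\paragraph{Main Theorem II}
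\emph{The same group $G$ has the following property. Let $X$ be a Hadamard space with $\gamma_X(r)=o(r)$. Then there is an $R>0$ such that, for every $1$-Lipschitz map $G\to X$, the preimages of the balls of radius $R$ have unbounded cardinality.}

\paragraph{Definitions}
\begin{itemize}
\item A Hadamard space is a complete $\CAT(0)$ space. Its dimension is the supremum of the covering dimensions of its compact subsets. This is Kleiner's geometric dimension \cite{kleiner}.
\item Finitely generated groups carry word metrics. A map $f\colon G\to X$ is a coarse embedding if it is Lipschitz and $d(f(g),f(h))\to\infty$ uniformly as $|g^{-1}h|\to\infty$.
\end{itemize}

\paragraph{The range of the theorems}
The question behind this paper is whether every finitely generated group embeds coarsely into some Hadamard space. We answer it in the negative for spaces of finite dimension. We do not settle it for arbitrary Hadamard spaces.

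Every Hadamard space satisfies $\gamma_X(r)\le 4r$, by \eqref{eqSubadd} below, so Main Theorem II asks only for an improvement on this bound by an unbounded factor. But there are spaces with no such improvement. In the Bruhat--Tits building of $\mathrm{SL}_{2r}(\IF_2((t)))$, the matrix $\big(\begin{smallmatrix}1&t^{-1}x\\0&1\end{smallmatrix}\big)$ moves the standard vertex by a distance proportional to $\sqrt{\rk x}$. Hence $\gamma_X$ grows linearly for the product of all these buildings.

\subsection{Earlier work}

\paragraph{Groups containing expanders}
Gromov \cite{gromov_rw} constructed groups whose Cayley graphs weakly contain expanders of large girth; see also Arzhantseva--Delzant \cite{AD} and Osajda \cite{osajda}. Such groups do not embed coarsely into Hilbert spaces or Hadamard manifolds. The same holds for Hadamard spaces whose singularities are bounded in the sense that the invariant of Izeki--Nayatani \cite{IN} is less than $1$.

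That argument breaks down for general singular spaces, already in dimension two. Gromov \cite{gromov_cat} and Kondo \cite{kondo} observed that expanders of large girth embed coarsely into $\CAT(0)$ cones over rescaled copies of themselves. We know of no earlier group which fails to embed into every $2$-dimensional Hadamard space.

\paragraph{Obstructions for singular targets}
Eskenazis--Mendel--Naor \cite{EMN} answered a question of Gromov \cite{gromov_ai} by finding a metric space that embeds coarsely into no Hadamard space. Their space does not have bounded geometry, so it does not embed into a finitely generated group. Mendel--Naor \cite{MN_hadamard} constructed expanders with respect to a particular Hadamard space for which random regular graphs are not expanders. The existence of expanders with respect to all Hadamard spaces is discussed as an open problem in \cite{eskenazis}.

\paragraph{Sources of the methods}
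We alternate a step that reduces the degree with a step that contracts the gradient. This is the scheme of Reingold--Vadhan--Wigderson \cite{RVW}, in the nonlinear form due to Mendel--Naor \cite{MN_super}. Martingales of barycenters are used as in \cite{MN_bary,EMN}. The resulting obstruction is a form of relative expansion, as studied by Arzhantseva--Tessera \cite{AT}. On the algebraic side we use the wreath product trick of B.~H.~Neumann and H.~Neumann \cite{NN}, and the windmills of Dahmani--Guirardel--Osin \cite{DGO}.

\subsection{Questions left open}

\begin{enumerate}
\item Is there a finitely generated group which embeds coarsely into no Hadamard space at all?
\item Can the group in Main Theorem I be finitely presented? Ours arises from a compactness argument, which does not provide a recursive presentation.
\end{enumerate}

\subsection{Plan of the construction}

We work with finite graphs mapped into a group, so that their edges are labeled by a finite set $S$. From such a graph $B$ we build a new one, $B^+$, in three steps.

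First we pass to the $n$-th power of $B$. A map from $B^n$ to a Hadamard space yields maps on $B$ whose gradient is smaller by a factor of order $\sqrt n$. The price is that there are now $|S|^n$ labels.

Second we reduce the number of labels. Each edge is replaced by a path of bounded length, all of whose information is carried by edges labeled in an abelian group. We call these edges chords. Chords with equal labels are grouped at random into copies of $\Lambda_r$, called clouds, in which a chord joins $x$ to $x+I$. The graph $B^+$ contains the rank-one steps of the clouds in place of the chords. This divides the logarithm of the number of labels by about $r$, so $r$ can be a fixed multiple of $n$. By \eqref{eqPoincare} it costs a factor $\sqrt{\gamma_X(r)}$ in the gradient, and the first step outweighs this if $\gamma_X(r)=o(r)$.

Third, the grouping creates new cycles, which must become relations of the group. A sparsity condition guarantees small cancellation for them, and $B^+$ inherits a weaker condition of the same kind.

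These steps make up Proposition~\ref{propMain}. In Section~\ref{secLimit} we iterate it and obtain $G$ as a limit of marked groups.

\section{Poincar\'e inequalities in Hadamard spaces}\label{secAnalysis}

This section contains everything that we need about the target. We use the following facts about a Hadamard space $X$.
\begin{itemize}
\item Any four points, with mutual distances $d_{ij}$, satisfy Reshetnyak's inequality \cite{sturm}
\begin{equation}\label{eqQuad}
d_{13}^2+d_{24}^2\le d_{23}^2+d_{41}^2+2d_{12}d_{34}\le d_{12}^2+d_{23}^2+d_{34}^2+d_{41}^2 .
\end{equation}
\item A finite family $(p_a)$ has a barycenter $\bar p$. For every $y\in X$, and every second family $(p_a')$, we have \cite{sturm}
\begin{equation}\label{eqBary}
d(y,\bar p)^2+\E_a\, d(\bar p,p_a)^2\le\E_a\, d(y,p_a)^2,\qquad d(\bar p,\bar p')\le\E_a\, d(p_a,p_a').
\end{equation}
\item A Lipschitz map from a subset of $\IR^k$ to $X$ extends to $\IR^k$ with the same Lipschitz constant (Lang--Schroeder \cite{LS}).
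\end{itemize}
For maps $f,g$ from a finite set to $X$ we put $d_2(f,g)=(\E\, d(f,g)^2)^{1/2}$.

\subsection{The rank metric}

For $F\colon\Lambda_r\to X$ let $\cE_s$ be the average of $d(F(x),F(x+A))^2$ over all $x$ and all $A$ of rank $s$. Call two matrices $A,A'$ independent if $\rk(A+A')=\rk A+\rk A'$. Apply \eqref{eqQuad} to the images of
\begin{equation}\label{eqSquare}
x,\quad x+A,\quad x+A+A',\quad x+A'
\end{equation}
and average over $x$ and over the independent pairs of ranks $s$ and $t$. Since $\mathrm{GL}_r\times\mathrm{GL}_r$ is transitive on the matrices of each rank, this gives
\begin{equation}\label{eqSubadd}
\cE_{s+t}\le\cE_s+\cE_t\qquad(s+t\le r).
\end{equation}

\begin{lem}\label{lemGap}
Let $\nu\ge 0$ and $m=\nu+2$. There is a $\theta\in(0,1)$ such that $\cE_m\le m^\theta\cE_1$ for every map from $\Lambda_m$ to a Hadamard space of dimension at most $\nu$.
\end{lem}

\begin{proof}
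Otherwise, after rescaling, there are maps $F_k\colon\Lambda_m\to X_k$ with $\dim X_k\le\nu$, $\cE_1=1$ and $\cE_m\to m$. We may assume that the pulled back distances converge to a pseudometric $\delta$ on $\Lambda_m$. It satisfies \eqref{eqQuad}, and by \eqref{eqSubadd} it has $\cE_s=s$ for all $s\le m$. So both inequalities in \eqref{eqQuad} are equalities for every quadruple \eqref{eqSquare} with $A,A'$ independent.

In particular opposite sides are equal: $\delta(x,x+A)$ does not change if we add to $x$ a matrix independent of $A$. If $\rk A<m$, the rank-one matrices independent of $A$ generate $\Lambda_m$, because the complement of a proper subspace spans $\IF_2^m$. Thus $\ell(A)=\delta(x,x+A)$ does not depend on $x$. The equality now reads $\ell(A+A')^2=\ell(A)^2+\ell(A')^2$, for independent $A,A'$ with $\rk(A+A')<m$.

As $\delta\neq0$, every generating set of rank-one matrices contains one with $\ell>0$. We can therefore successively choose rank-one matrices $a_1,\dots,a_{\nu+1}$ with $\ell(a_i)>0$, each independent of the sum of its predecessors. Their subset sums are isometric to the vertices of a non-degenerate box $Q\subset\IR^{\nu+1}$, which we center at $0$.

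Regard $F_k$ as a map on these vertices, and extend it to a $(1+o(1))$-Lipschitz map $\Phi_k\colon Q\to X_k$. Choose linearly independent vertices $v_1,\dots,v_{\nu+1}$ and put
\[\Psi_k(y)=\big(|v_i|-d(y,F_k(v_i))\big)_i\in\IR^{\nu+1}.\]
Using the opposite vertex $-v_i$ for the lower bound, we get
\[2|v_i|-|v_i+p|-o(1)\le d(\Phi_k(p),F_k(v_i))\le|v_i-p|+o(1)\]
for $p\in Q$. Hence $\Psi_k\Phi_k(p)=Jp+O(|p|^2)+o(1)$ with an invertible linear map $J$. On a small sphere about $0$, and for large $k$, this map avoids $0$ and has non-zero degree. So every continuous map on the compact set $\Phi_k(Q)$ which is close enough to $\Psi_k$ has a zero. But a map to $\IR^{\nu+1}$ from a compact metric space of dimension at most $\nu$ can be approximated by maps without zeros \cite[Theorem VI~1]{HW}. This is a contradiction.
\end{proof}

\begin{prop}\label{propDim}
If $\dim X\le\nu$, then $\gamma_X(r)\le C_\nu r^\theta$, where $C_\nu$ and $\theta<1$ depend only on $\nu$.
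\end{prop}

\begin{proof}
Let $F\colon\Lambda_r\to X$ and $ms\le r$. Apply Lemma~\ref{lemGap} to the maps
\[\Lambda_m\ni y\mapsto F\big(x+U((y\otimes I_s)\oplus 0)U'\big)\]
and average over $x\in\Lambda_r$ and $U,U'\in\mathrm{GL}_r(\IF_2)$. This gives $\cE_{ms}\le m^\theta\cE_s$, and so $\cE_{m^k}\le m^{k\theta}\cE_1$. Expanding $s$ in base $m$ and using \eqref{eqSubadd}, we find $\cE_s\le C s^\theta\cE_1$ for all $s\le r$. The left side of \eqref{eqPoincare} is a convex combination of the $\cE_s$, and the average on its right side is at least $\cE_1/4$.
\end{proof}

\subsection{Block systems and their powers}

Let $\Gamma$ be a group and $S\subset\Gamma$ a finite symmetric set containing $1$.

\begin{defn}
A \emph{block system} of degree $q$ over $(\Gamma,S)$ consists of
\begin{itemize}
\item a non-empty finite set $B$ with an equivalence relation $\sim$, whose classes are called blocks;
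\item permutations $\sigma_1,\dots,\sigma_q$ of $B$ which preserve each block, and at least a quarter of which are the identity;
\item a map $\phi\colon B\to\Gamma$ which is injective on each block.
\end{itemize}
We write $\phi(x,y)=\phi(x)^{-1}\phi(y)$. We require that $\phi(x,\sigma_ax)\in S$ for all $x$ and $a$, and that the word length $|\phi(x,y)|_S$ is finite for $x\sim y$. The \emph{size} of the system is the maximum of $|B|$ and these word lengths.

For a finite set $\Omega$ and a map $f\colon\Omega\times B\to X$ we put
\[\nabla f=\big(\E_{\omega,x,a}\,d(f(\omega,x),f(\omega,\sigma_ax))^2\big)^{1/2}.\]
We call $f$ $\kappa$-Lipschitz if $d(f(\omega,x),f(\omega,y))\le\kappa|\phi(x,y)|_S$ whenever $x\sim y$.
\qed
\end{defn}

For $\mathbf a\in\{1,\dots,q\}^n$ let $\sigma_{\mathbf a}$ act coordinatewise on $B^n$. A map on $\Omega\times B^n$ may be viewed as a map on $(\Omega\times B^{n-1})\times B$ by singling out the $i$-th coordinate. We denote the corresponding gradient by $\nabla_i$.

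\begin{lem}\label{lemPower}
Let $F\colon\Omega\times B^n\to X$ be $\kappa$-Lipschitz in each of the $n$ coordinates, and put $\cE^2=\E_{\omega,v,\mathbf a}\,d(F(\omega,v),F(\omega,\sigma_{\mathbf a}v))^2$.

Then there are an index $i$ and a map $g\colon\Omega\times B^n\to X$, $\kappa$-Lipschitz in the $i$-th coordinate, with $d_2(F,g)\le4\cE$ and $\nabla_ig\le4\cE/\sqrt n$.
\end{lem}

\begin{proof}
We suppress $\omega$. Put $F_n=F$, and let $F_{i-1}(v)$ be the barycenter over $a$ of the points $F_i(v_1,\dots,\sigma_av_i,\dots,v_n)$. For uniformly random $v$ and $\mathbf a$ put
\[M_i=F_i(\sigma_{a_1}v_1,\dots,\sigma_{a_i}v_i,v_{i+1},\dots,v_n).\]
Then $M_{i-1}$ is the barycenter of $M_i$ over $a_i$. Applying \eqref{eqBary} repeatedly with $y=F(v)$ gives
\[\E\, d(F(v),M_i)^2\le\cE^2\quad\text{for all }i,\qquad\sum_{i=1}^n\E\, d(M_{i-1},M_i)^2\le\cE^2 .\]
Fix an $i$ whose term in the sum is at most $\cE^2/n$, and put
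\[g(v)=F_i(\sigma_{a_1}v_1,\dots,\sigma_{a_{i-1}}v_{i-1},v_i,\dots,v_n).\]
This equals $M_i$ when $\sigma_{a_i}$ is the identity, which has probability at least $1/4$. Hence $\E\, d(F(v),g(v))^2\le4\cE^2$ and $\E\, d(M_{i-1},g(v))^2\le4\cE^2/n$. Since $M_i=g(v_1,\dots,\sigma_{a_i}v_i,\dots,v_n)$, it follows that $\E(\nabla_ig)^2\le9\cE^2/n$.

Now fix $a_1,\dots,a_{i-1}$ so that $d_2(F,g)^2+n(\nabla_ig)^2\le13\cE^2$. The Lipschitz bound follows from the second part of \eqref{eqBary}, since barycenters were taken only in the coordinates after the $i$-th.
\end{proof}

\section{Small cancellation on trees}

We need a Greendlinger lemma under a non-metric hypothesis. We prove it by the windmill method of \cite{DGO}.

Let a group $P$ act on a simplicial tree $T$ and on a set $\cY$. Suppose that to each $Y\in\cY$ are assigned, equivariantly, a subtree $T_Y$ and a subgroup $H_Y$ of the stabilizer of $Y$. Suppose also that the $T_Y$ cover $T$. Let $\cN$ be the normal subgroup generated by all the $H_Y$.

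A \emph{piece} of $Y$ is a segment contained in $T_Y\cap T_{Y'}$ for some $Y'\ne Y$. Let $\pi_Y$ be the nearest point projection to $T_Y$. Let $d_Y(a,b)$ be the least number of pieces of $Y$ needed to cover $[\pi_Ya,\pi_Yb]$, taken to be $0$ if this segment is a point. This is an $H_Y$-invariant pseudometric on $T$, possibly with infinite values. For $Y'\neq Y$ the tree $T_{Y'}$ has $d_Y$-diameter at most $1$.

\begin{lem}\label{lemGreen}
Assume that $d_Y(a,ha)\ge6$ for all $Y\in\cY$, $a\in T$ and $1\ne h\in H_Y$.

Then for every $o\in T$ and $1\neq g\in\cN$ there are $Y\in\cY$ and $1\ne h\in H_Y$ with $d_Y(ho,go)\le3$.
\end{lem}

\begin{proof}
Consider pairs $(U,\cU)$, where $\cU\subset\cY$ and $U$ is a closed connected subset of $T$ containing $o$ and the $T_Y$ for $Y\in\cU$. We require:
\begin{enumerate}
\item the group $\cN_\cU=\langle H_Y:Y\in\cU\rangle$ preserves $U$ and $\cU$, and its non-trivial elements satisfy the conclusion;
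\item $U$ has $d_Y$-diameter at most $2$ for every $Y\notin\cU$.
\end{enumerate}
The pair $(\{o\},\emptyset)$ qualifies. Given such a pair, let $\cV$ consist of those $Y\notin\cU$ for which $T_Y$ meets $U$. Put
\[U^*=U\cup\bigcup_{Y\in\cV}T_Y,\qquad\cN'=\cN_{\cU\cup\cV},\qquad U'=\cN'U^*,\qquad\cU'=\cN'(\cU\cup\cV).\]
We show that $(U',\cU')$ qualifies again. This proves the lemma, because $U'$ contains all edges meeting $U$, so that repeating the step exhausts $\cY$. Note that $U'$ is connected, since every generator of $\cN'$ moves $U^*$ to a set meeting $U^*$.

For $Y\in\cV$ call a point $a$ \emph{$Y$-near} if $d_Y(a,U)\le1$. All points of $U$, and of $T_{Y'}$ for $Y'\in\cV\setminus\{Y\}$, are $Y$-near. Any two $Y$-near points are at distance at most $4$. So if $a$ is $Y$-near and $1\ne h\in H_Y$, then
\begin{equation}\label{eqPing}
d_Y(ha,a')\ge2\quad\text{for every $Y$-near point }a'.
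\end{equation}
For $Y'\in\cV\setminus\{Y\}$ this implies $\pi_Y(ha)\notin\pi_Y(T_{Y'})$. Therefore $ha$ and $\pi_Y(ha)\in T_Y$ have the same projection to $T_{Y'}$, and $ha$ is $Y'$-near. The latter also holds if $a\in T_Y$.

Every $g\in\cN'\setminus\cN_\cU$ can be written as $h_1\cdots h_mg_0$ with $m\geq1$, $g_0\in\cN_\cU$, $1\ne h_i\in H_{Y_i}$, $Y_i\in\cV$ and $Y_i\ne Y_{i+1}$. By induction on $m$, the point $h_1^{-1}ga$ is $Y_1$-near for all $a\in U$, and for all $a\in U^*$ with $ga\notin T_{Y_1}$. Taking $a=o$ gives $d_{Y_1}(h_1o,go)\le3$. This proves the first requirement.

For the second, let $Y\notin\cU'$. Then $T_Y$ is disjoint from all $\cN'$-translates of $U$. It suffices to bound $d_Y(a,b)$ for $a,b\in T_Y\cap U'$. After translating by $\cN'$ we have $a\in U^*$ and $b\in h_1\cdots h_mU^*$, and we take $m$ as small as possible.

If $m\ge1$, minimality shows that $a,b\notin T_{Y_1}$. So $a$ and $h_1^{-1}b$ are $Y_1$-near, and $d_{Y_1}(a,b)\ge2$ by \eqref{eqPing}. This is impossible for two points of $T_Y$. Hence $m=0$, and $a,b$ lie in the trees of two members of $\cV$. Both trees contain the point $\pi_Y(U)$, so $d_Y(a,b)\le2$.
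\end{proof}

\section{Compression of block systems}

In this section we carry out the inductive step. The following condition says that two randomly placed blocks have little overlap.

\begin{defn}
A point $x$ of a block system $B$ \emph{sees} $g\in\Gamma$ if $\phi(x,y)=g$ for some $y\sim x$. Let $\rho_B(g)=\rho_B(g^{-1})$ be the proportion of points that see $g$.

A sequence $B_1,\dots,B_N$ of block systems over $(\Gamma,S)$ is \emph{$\eta$-sparse} if the function $\rho=\max_j\rho_{B_j}$ satisfies
\[\sum_{y\sim x}\rho(\phi(x,y))^\eta\le2\]
for every $j$ and every $x\in B_j$.
\qed
\end{defn}

\begin{prop}\label{propMain}
Fix $\varepsilon>0$, a power of two $\eta\le2^{-10}$, and integers $r\ge2$, $1\le n\le r$ and $z\ge5r^2/\eta$. Let $B_1,\dots,B_N$ be an $\eta$-sparse sequence of degree $q$ over $(\Gamma,S)$, where $q^n$ divides $2^{r^2}$ and $|S|^n\le2^{zr}$.

Then there is a $2^{10}\eta$-sparse sequence $B_1^+,\dots,B_N^+$ of degree $4^{r+1}$ over a pair $(\Gamma^+,S^+)$ with $|S^+|\le2^{4z}$, such that the following hold.
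\begin{enumerate}
\item[(a)] The size of $B_j^+$ is bounded in terms of $\varepsilon,\eta,r,n,z,j$ and a bound for the sizes of $B_1,\dots,B_j$.
\item[(b)] Let $X$ be a Hadamard space and let $f\colon\Omega\times B_j^+\to X$ be $\kappa$-Lipschitz. Put
\[\Delta=\sqrt{\gamma_X(r)}\,\nabla f+\sqrt\varepsilon\, r\kappa.\]
Then there are a finite set $\Omega'$, a $12r\kappa$-Lipschitz map $g\colon\Omega'\times B_j\to X$ and a map $\pi\colon\Omega\times B_j^+\to\Omega'\times B_j$ with
\[\nabla g\le400\Delta/\sqrt n,\qquad d_2(f,g\circ\pi)\le400\Delta.\]
All fibers of $\pi$ have the same cardinality, which is at least $2$. The preimage of each set $\{\omega'\}\times(\text{block})$ lies in a set $\{\omega\}\times(\text{block})$.
\end{enumerate}
\end{prop}

The proof takes up the rest of the section. We put
\[\eta^+=2^{10}\eta,\qquad\Lambda=\Lambda_r,\qquad Z=\IF_2^z,\qquad W=\mathrm{Hom}(\IF_2^r,Z)\times\IF_2.\]
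An element of $W$ is called even or odd according to its last coordinate. We choose an injection $s\mapsto w_s$ of $S^n$ into the even elements. We also choose a map $\Lambda\to\{1,\dots,q\}^n$ with fibers of equal size. Through it each $\lambda\in\Lambda$ gives a permutation $\sigma_\lambda$ of $B_j^n$. The blocks of $B_j^n$ are the products of blocks, and $\phi\colon B_j^n\to\Gamma^n$ is defined coordinatewise.

\subsection{Subdividing the edges}

Let $\Pi=(\Gamma^n)^\IZ\rtimes\langle b\rangle$ be the unrestricted wreath product with $\IZ$, where conjugation by $b$ shifts sequences one step to the right. For $h\in\Gamma^n$ let $\hat h$ be the sequence with entry $h$ at position $0$, and $\vec h$ the one with entry $h$ at all positions $\ge0$. All other entries are $1$. We call the sequences $\vec h$ \emph{steps}. Note that $\hat h=\vec h\,b\,\vec h^{-1}b^{-1}$.

Let $k_1,\dots,k_4$ be a basis of $\IF_2^4$ and put
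\[\Gamma'=(\Pi\times\IF_2^4\times\Lambda)^W\rtimes W.\]
We identify $\Pi\times\IF_2^4\times\Lambda$ with the functions supported at $0\in W$. Let $\beta\in\Gamma'$ be the function with value $\vec s$ at $w_s$, for each $s\in S^n$, and trivial elsewhere. For $s\in S^n$ and odd $\mu\in W$ put $\mu'=\mu+w_s$ and
\begin{align*}
(\alpha_1,\dots,\alpha_8)&=(\mu,\mu',\mu',\mu,\mu,\mu',\mu',\mu),\\
(\tau_1,\dots,\tau_8)&=(k_1,\ \beta k_2,\ k_3,\ bk_4,\ k_1,\ \beta^{-1}k_2,\ k_3,\ b^{-1}k_4).
\end{align*}
The partial sums of the $\alpha_t$ are $\mu,w_s,\mu,0,\mu,w_s,\mu,0$, and the conjugate of $\beta$ by $w_s$ has value $\vec s$ at $0$. Therefore
\begin{equation}\label{eqWord}
\alpha_1\tau_1\cdots\alpha_8\tau_8=\hat s.
\end{equation}

Let $B_j'$ be the disjoint union of copies of $B_j^n\times\Lambda\times\{1,\dots,8\}\times\{\pm\}$, one for every function $\mu$ from $B_j^n\times\Lambda$ to the odd elements of $W$. A block of $B'_j$ consists of the points of one copy that lie over one block of $B_j^n$. Using the $\alpha_t$ that belong to $s=\phi(v,\sigma_\lambda v)$ and $\mu(v,\lambda)$, we put
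\[\phi'(v,\lambda,t,-)=\widehat{\phi(v)}\,\lambda\,\alpha_1\tau_1\cdots\alpha_{t-1}\tau_{t-1},\qquad\phi'(v,\lambda,t,+)=\phi'(v,\lambda,t,-)\,\alpha_t.\]

The pair $e=\{(v,\lambda,t,\pm)\}$ is a \emph{chord}, with \emph{label} $\alpha_t$ and \emph{base} $\{v,\sigma_\lambda v\}$. Its \emph{anchor} is $v$ if $t\le2$, and $\sigma_\lambda v$ otherwise. Both its points map into one coset $\xi_eW$, where $\xi_e$ is a function on $W$. Since $\mu$ ranges over all functions, the anchors of the chords with any given odd label are equidistributed in $B_j^n$.

A \emph{link} joins $(v,\lambda,t,+)$ to $(v,\lambda,t+1,-)$ if $t<8$, and to $(\sigma_\lambda v,\lambda,1,-)$ if $t=8$. By \eqref{eqWord}, $\phi'$ changes along it by $\tau_t$.

\begin{lem}\label{lemChords}
Let $e\ne e'$ be chords in one block of $B'_j$, and put $\xi=\xi_e^{-1}\xi_{e'}$.
\begin{enumerate}
\item We have $W\cap\xi W\xi^{-1}=1$. In particular $\xi\notin W$.
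\item Suppose that $e,e'$ have disjoint bases. Let $u,u'$ be their anchors and $h=\phi(u,u')$. Then every pair of chords in a block of some $B'_i$ which gives the same double coset $W\xi W$ also gives the same element $h$.
\end{enumerate}
\end{lem}

\begin{proof}
Away from $0\in W$ the $\Pi$-component of $\xi_e$ is a step, and so the same is true for $\xi$. At $0$ the $\Pi$-component of $\xi_e$ is
\[\widehat{\phi(v)},\qquad\widehat{\phi(v)}\,\vec s,\qquad\widehat{\phi(v)}\,\vec s\,b,\qquad\widehat{\phi(v)}\,\hat s\,b\]
for $t\in\{1,2\},\{3,4\},\{5,6\},\{7,8\}$ respectively. Write it as $\zeta b^\epsilon$. The sequence $\zeta$ is trivial at negative positions and constant at positive ones. Moreover $\zeta(0)$ is the image under $\phi$ of the anchor, and $\zeta(0)\zeta(1)^{-1}$ is the image of $v$ if $t\le6$ and of $\sigma_\lambda v$ otherwise. Define $\zeta'$ in the same way for $e'$.

The sequence occurring in $\xi(0)$ is $\chi(i)=(\zeta^{-1}\zeta')(i+\epsilon)$. For $\epsilon=0$ it is a step exactly when $\zeta(0)\zeta(1)^{-1}=\zeta'(0)\zeta'(1)^{-1}$. For $\epsilon=1$ it is a step exactly when $\zeta(0)=\zeta'(0)$. So $\chi$ is not a step if the bases are disjoint. Nor is it a step if $e$ and $e'$ have the same $\lambda$ and $t$.

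If $\chi$ is not a step, it determines $h$: we have $h=\chi(-1)$ if $\chi(-1)\neq1$, and $h=\chi(0)$ otherwise. The double coset determines $\xi$ up to translation by $W$, and hence determines its only sequence which is not a step. This proves the second claim.

For the first, $W\cap\xi W\xi^{-1}$ is the group of translations preserving $\xi$. The $k_i$-component of $\xi_e$ is supported on one point if $i<t\le i+4$, and vanishes otherwise. So if $e,e'$ have different $t$, some $k_i$-component of $\xi$ is supported on exactly one point. If they have different $\lambda$, this holds for the $\Lambda$-component. In the remaining case exactly one sequence in $\xi$ is not a step. In each case no non-zero translation preserves $\xi$.
\end{proof}

Put $P=\Gamma'*_W(W\times Z)$, and let $T$ be the Bass--Serre tree, with edge set $P/W$. A \emph{turn} is a pair of distinct edges with a common vertex. We give each turn a weight in $(0,1]$.
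\begin{itemize}
\item A turn at a coset of $W\times Z$ has weight $|\Lambda|/|Z|$.
\item A turn $(pW,p\xi W)$ at a coset of $\Gamma'$ has weight $\rho(h_1)\cdots\rho(h_n)$ if $W\xi W$ arises as in Lemma~\ref{lemChords}(2), with $h=(h_1,\dots,h_n)$. Otherwise it has weight $1$.
\end{itemize}
These weights are symmetric and $P$-invariant. The \emph{length} of a turn is minus the logarithm of its weight. The length $|\gamma|$ of a segment $\gamma$ is the sum of the lengths of the turns at its interior vertices. From now on length is always meant in this sense.

By the lemma and the equidistribution of anchors we have:
\begin{equation}\label{eqFreq}
\begin{minipage}{0.85\textwidth}
Among the chords of $B'_j$ with a given label, the proportion which form a given double coset with another chord of their block is at most the weight of that double coset.
\end{minipage}
\end{equation}

\subsection{Random clouds}

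A \emph{cloud} with odd label $\alpha=(\alpha',1)$ consists of $|\Lambda|/2$ chords with label $\alpha$, together with two pieces of data. The first is an identification of their points with $\Lambda$ under which the chords are the pairs $\{x,x+I\}$. The second is an injection $\iota\colon\Lambda/\langle I\rangle\to Z$. We map the cloud to $W\times Z$ by
\[\psi(x)=\big((\alpha'\circ x,\ x_{11}),\ \iota(x)\big).\]
Along each chord $\psi$ changes by $\alpha$, just as $\phi'$ does. To \emph{break} a cloud is to replace it by $|\Lambda|/2$ degenerate clouds, each consisting of one chord with the restriction of $\psi$.

An \emph{arrangement} is a partition of the chords of some copies of $B_j'$ into clouds, some of which may have been broken. We regard it as a bipartite graph whose vertices are the blocks and the clouds, and whose edges are the chords.

Let $x$ be a point of an arrangement. Pass to the universal cover of its component, and lift the points along with the chords. There is a unique map from the lifted points to $P$ which sends a chosen lift of $x$ to $1$, and which is a left translate of $\phi'$ on each block and of $\psi$ on each cloud. We call it the \emph{development} at $x$. It induces a map from the universal cover to $T$. By Lemma~\ref{lemChords}(1) and the injectivity of $\iota$, this map is locally injective, so it is an isomorphism onto a subtree $T_x$. Since labels are non-zero, the development is injective on points as well.

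All paths will be reduced edge paths. Paths and cycles in an arrangement inherit lengths from $T$; for a cycle all its turns are counted. Two paths are \emph{congruent} if their developments are $P$-translates of each other. A path is \emph{simple} if its turns are at distinct vertices. Two paths are \emph{disjoint} if no vertex carries a turn of both.

In a block, each anchor belongs to $8|\Lambda|$ chords, and at most $32|\Lambda|$ chords have a base meeting a given base. By sparsity, the $\eta$-th powers of the weights of the turns from a given chord through its block sum to at most
\[8|\Lambda|2^n+32|\Lambda|\le2^{3r^2-1}.\]
The corresponding sum through its cloud is at most $|\Lambda|^2|Z|^{-\eta}\le2^{-3r^2}$. The two kinds of turns alternate, so summing a geometric series gives
\begin{equation}\label{eqCount}
\sum_{\gamma\text{ with first edge }e}\exp(-\eta|\gamma|)\le C:=2^{4r^2}
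\end{equation}
for every chord $e$. In particular at most $Ce^{\eta t}$ of these paths have length at most $t$.

Put $A_j=|B_j'|$ and $c_j=n\log|B_j|+\log|Z|$. Every turn in an arrangement on copies of $B_j'$ has length at most $c_j$. For a multiple $L_j$ of $|\Lambda|$ we put
\[M_j=L_j^{2/\eta^+}\ge L_j^2,\qquad D_j=4\log M_j.\]

\begin{lem}\label{lemRandom}
There are $L_1\le\dots\le L_N$, bounded as in Proposition~\ref{propMain}(a), with $L_j\ge A_j$ and $D_j\ge100c_j$, and arrangements $\cG_j$ with the following properties. Each $\cG_j$ is a disjoint union of $M_j$ arrangements, each on $L_j$ copies of $B'_j$, and:
\begin{enumerate}
\item[(G1)] Every embedded cycle in $\cG_j$ has length greater than $64D_j$.
\item[(G2)] No two disjoint simple paths in $\cG_j$ of length at least $D_j$ are congruent.
\item[(G3)] For $i<j$, no simple path in $\cG_j$ is congruent to a path in $\cG_i$ of length at least $D_i$.
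\item[(G4)] Let $\gamma$ be a path in $T$ with first edge $W$ and $|\gamma|\le6D_j$. Then the proportion of points $x$ of $\cG_j$ with $\gamma\subset T_x$ is at most $2e^{-|\gamma|/100}$.
\item[(G5)] The proportion of points of $\cG_j$ in broken clouds is at most $\varepsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
We construct the $\cG_j$ in order and drop the index $j$. All asymptotic statements refer to $L\to\infty$, with constants depending only on the data allowed in (a).

A \emph{sample} is a uniformly random arrangement without broken clouds on $L$ copies of $B'$. Such arrangements exist, because the number of chords with a given odd label is a positive multiple of $L$. We take $M$ independent samples.

\emph{The basic estimate.} Let $\gamma$ be a path in $T$ with first edge $W$ and $|\gamma|\le64D$. Say that $\gamma$ \emph{occurs} at $x$ if it lies in $T_x$ and projects to a simple path. We claim that in one sample
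\begin{equation}\label{eqBasic}
\E\,\#\{x:\gamma\text{ occurs at }x\}\le LA\,e^{-|\gamma|}.
\end{equation}
Follow $\gamma$ from a uniformly random point, and reveal each cloud when the path turns in it. A turn in a cloud has length at least $1$, so only $O(\log L)$ chords are ever revealed. If the first turn is in a block, then by \eqref{eqFreq} it is possible with probability at most its weight.

At a turn in a cloud, simplicity requires the cloud to be a new one. The required difference of two values of $\iota$ is then present with probability at most $|\Lambda|/(2|Z|)$, which is half the weight. If it is present, the outgoing chord is uniformly distributed among the unrevealed chords with the same label. These make up at least half of the chords with that label. So by \eqref{eqFreq} the next turn is possible with probability at most twice its weight. Multiplying these bounds proves \eqref{eqBasic}.

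The same proof works conditionally on the clouds in which a given simple path of length at most $64D$ turns, if we count only the occurrences disjoint from that path.

\emph{Property (G2).} It suffices to consider lengths in $[D,D+c]$. By \eqref{eqCount} there are at most $MLAC e^{\eta(D+c)}$ choices for the first path. Its development has at most $|W|$ translates with first edge $W$. By the conditional form of \eqref{eqBasic}, the expected number of offending pairs is
\[O\big(M^2L^2e^{-(1-\eta)D}\big)=O(M^{-1+4\eta})=o(1).\]

\emph{Property (G4).} For $|\gamma|\le6D$ let $p_\gamma\in[0,1]$ be the proportion of points of one sample at which $\gamma$ occurs. By \eqref{eqCount} we have $\sum_\gamma p_\gamma\le CM^{24\eta}$, and so the variances of the $p_\gamma$ sum to at most $CM^{24\eta}$. By Chebyshev's inequality and \eqref{eqBasic}, outside an event of probability $O(M^{24\eta-1/2})=o(1)$, the average of each $p_\gamma$ over the $M$ samples is at most
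\[e^{-|\gamma|}+M^{-1/4}=e^{-|\gamma|}+e^{-D/16}\le2e^{-|\gamma|/100}.\]
This gives (G4) as soon as (G1) holds, since all paths of this length are then simple.

\emph{Properties (G1), (G3) and (G5).} We break one cloud on each cycle that violates (G1). Cut open at a cloud, such a cycle is a simple path of length at most $64D$. One sample contains at most $LACe^{64\eta D}=O(L^{3/2})$ such paths. Given the clouds in which a path turns, its end chords lie together in one further cloud with probability $O(1/L)$. So we expect $O(L^{1/2})$ offending cycles per sample, and the expected proportion of points affected is $o(1)$.

Next, for each $i<j$, consider the simple paths congruent to a path in $\cG_i$ with length in $[D_i,D_i+c_i]$. Each has at least two turns, so it turns in a cloud, and we break one such cloud. By \eqref{eqCount} and \eqref{eqBasic}, the expected proportion of points affected is at most
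\[|\Lambda|\,|W|\,M_iL_iA_iC\,e^{\eta(D_i+c_i)-D_i}.\]
This number does not depend on $j$ and tends to $0$ as $L_i\to\infty$. When choosing $L_i$ we require it to be at most $2^{-i}\varepsilon/4$.

Breaking clouds creates no new paths or cycles, so it preserves what we proved about (G2) and (G4). By Markov's inequality, all five properties hold with positive probability once $L$ is large.
\end{proof}

\subsection{The quotient group}

Choose a point $x_0$ in each component of each $\cG_j$. The development at $x_0$ identifies the deck group with a subgroup $H\le P$ acting freely on $T_{x_0}$. Let $\cY$ contain the disjoint union of the sets $P/H$, one for each component. For $Y=pH$ put $T_Y=pT_{x_0}$ and $H_Y=pHp^{-1}$. We also add to $\cY$ every edge of $T$, with trivial group.

Each point $x$ determines a member $Y_x$ with tree $T_x$, namely the one in which a lift of $x$ lies at $1\in P$. Distinct points determine distinct members, because developments are injective.

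\begin{lem}\label{lemPieces}
If $Y$ comes from $\cG_j$, then every piece of $Y$ has length less than $6D_j$.
\end{lem}

\begin{proof}
Let the piece be shared with $Y'$. If $Y'$ is an edge, the piece has length $0$. If $Y'$ comes from $\cG_i$ with $i\ne j$, then its length is less than $\min(D_i,D_j)$. Indeed, a shortest subpath of at least this length would project to simple paths by (G1), contradicting (G3).

So let $Y'$ come from $\cG_j$ too, and drop the index $j$. Suppose that there is a common path with length in $[6D,6D+c]$, and let $\gamma,\gamma'$ be its two projections. By (G1) both are embedded, and their intersection is empty or connected. Number the interior vertices consecutively. For an interval $J$ of these numbers, write $\gamma|J$ for the subpath with the corresponding turns.

Split the numbers into consecutive intervals $J_1,J_2,J_3$ such that $\gamma|J_1$ and $\gamma|J_3$ have lengths in $[D,D+c]$. Then $\gamma|J_2$ has length more than $3D$. By (G2), $\gamma|J_1$ and $\gamma'|J_1$ turn at a common vertex, and so do $\gamma|J_3$ and $\gamma'|J_3$. Hence there is an integer $s$ such that $\gamma(l)=\gamma'(l+s)$ for all $l$ from some element of $J_1$ to some element of $J_3$. By symmetry we may assume $s\ge0$.

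If $s=0$, then $Y'=pY$ for some $p$ fixing the part of the piece indexed by $J_2$. This part has a turn in a block, so $p=1$ by Lemma~\ref{lemChords}(1). This contradicts $Y\ne Y'$.

If $s>0$, then for every interval $J\subset J_2$ the path $\gamma|J=\gamma'|(J+s)$ is congruent to $\gamma|(J+s)$. Let $J$ be an initial interval of $J_2$ for which $\gamma|J$ has length in $[D,D+c]$. Let $k\ge1$ be minimal such that $J+ks$ is disjoint from $J$. By induction on $l<k$, the path $\gamma|(J+ls)$ is congruent to $\gamma|J$ and overlaps it, so $J+ls\subset J_2$. Thus $\gamma|J$ and $\gamma|(J+ks)$ are disjoint and congruent, contradicting (G2).
\end{proof}

Let $Y$ come from $\cG_j$. A segment covered by $k$ pieces of $Y$ has length at most $7kD_j$. On the other hand, for $a\in T_Y$ and $1\ne h\in H_Y$ the projection of $[a,ha]$ contains an embedded cycle, and so
\begin{equation}\label{eqLong}
|[a,ha]|>63D_j.
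\end{equation}
Hence Lemma~\ref{lemGreen} applies. Put $\bar P=P/\cN$. On each component the development descends to a map $\bar\phi$ from the points to $\bar P$.

Let $x,y$ be points of one component. Among the images $g\in P$ of the lifts of $y$ under the development at $x$, choose one for which the path with first edge $W$ and last edge $gW$ is shortest. Denote this element by $g(x,y)$ and the path by $\gamma(x,y)$.

\begin{lem}\label{lemOverlap}
If $\bar\phi(x,y)=\bar\phi(x',y')$ and $x\ne x'$, then $g(x,y)=g(x',y')$. In particular $\gamma(x,y)$ is a common piece of $Y_x$ and $Y_{x'}$.
\end{lem}

\begin{proof}
Let $o_1,o,o'$ be the midpoints of the edges $W$, $g(x,y)W$ and $g(x',y')W$. Suppose that the element $g(x',y')g(x,y)^{-1}$ of $\cN$ is non-trivial. Lemma~\ref{lemGreen} then gives $Y$ and $1\ne h\in H_Y$ with $d_Y(ho,o')\le3$.

If $Y$ is neither $Y_x$ nor $Y_{x'}$, then $d_Y(o,o')\le d_Y(o,o_1)+d_Y(o_1,o')\le2$. So $d_Y(o,ho)\le5$, which is impossible.

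Suppose that $Y=Y_x$, where $x$ lies in $\cG_j$. Then $d_Y(o_1,ho)\le4$, so $[o_1,ho]$ has length at most $28D_j$. By the choice of $g(x,y)$ the same holds for $[o_1,o]$. Hence $|[o,ho]|\le56D_j+c_j$, contradicting \eqref{eqLong}. The case $Y=Y_{x'}$ is symmetric, with $h^{-1}o'$ in place of $ho$.
\end{proof}

It follows that $\bar\phi$ is injective on each component. Indeed, if $\bar\phi(x,y)=1=\bar\phi(y,y)$ with $x\ne y$, then $g(x,y)=g(y,y)=1$, although the development is injective.

Define $\bar\rho$ in the same way as $\rho$, using $\bar\phi$ and the components of the $\cG_j$ as blocks. Let $x,y$ lie in one component of $\cG_j$. If no point other than $x$ sees $\bar\phi(x,y)$, then $\bar\rho(\bar\phi(x,y))\le1/M_j$. Otherwise, by Lemma~\ref{lemOverlap}, $\gamma(x,y)$ is a piece of $Y_{x'}$ for every point $x'$ that sees this element. Lemma~\ref{lemPieces} and (G4) then give
\[\bar\rho(\bar\phi(x,y))\le2e^{-|\gamma(x,y)|/100}.\]
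A component has at most $L_jA_j$ points, and each path $\gamma(x,y)$ belongs to at most two points $y$. Since $\eta^+\ge100\eta$, we obtain from \eqref{eqCount}
\begin{equation}\label{eqAlmost}
\sum_y\bar\rho(\bar\phi(x,y))^{\eta^+}\le L_jA_jM_j^{-\eta^+}+4C\le5C.
\end{equation}

\subsection{The compressed systems}

\begin{proof}[Proof of Proposition~\ref{propMain}]
Put $\Gamma^+=\bar P\times Z$. Let $B_j^+$ consist of one copy of the set of points of $\cG_j$ for every map $\zeta$ from this set to $Z$. On that copy put $\phi^+=(\bar\phi,\zeta)$. The blocks are the components in each copy.

For $\bar g\ne1$, the proportion of points of $B_j^+$ that see a given element of $\{\bar g\}\times Z$ is at most $\bar\rho(\bar g)/|Z|$. By \eqref{eqAlmost}, the sum in the definition of $\eta^+$-sparsity is therefore at most $1+5C|Z|^{-\eta^+}\le2$.

For each pair $u,u'\in\IF_2^r$ we use four permutations of $B_j^+$:
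\begin{enumerate}
\item the identity;
\item the permutation exchanging the two ends of every link;
\item the map $(v,\lambda,1,-)\mapsto(v,\lambda+u\otimes u',1,-)$, fixing all other points;
\item the map $x\mapsto x+u\otimes u'$ on every unbroken cloud, fixing all other points.
\end{enumerate}
This gives degree $4^{r+1}$. Let $\bar S\subset\bar P$ consist of the images of the $\tau_t^{\pm1}$, of the matrices of rank at most $1$ in $\Lambda\le\Gamma'$, and of the elements of $W\times Z$ whose component in $\mathrm{Hom}(\IF_2^r,Z)$ has rank at most $1$. Put $S^+=\bar S\times Z$. This set contains the changes of $\phi^+$ under all the permutations, and
\[|S^+|\le(16+4^r+2^{2z+r+1})\,2^z\le2^{4z}.\]

Elements of $W\times Z$ and of $\Lambda$ have word length at most $r$ with respect to $\bar S$. By \eqref{eqWord}, each $\hat s$ with $s\in S^n$ has word length at most $8(r+1)\le12r$. So the word lengths within a block of $B_j'$ or within a cloud are bounded in terms of $r$ and the size of $B_j$. Since components are connected, this and the bound on $L_j$ prove (a).

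For (b), write
\[B_j^+=\Theta\times B_j^n\times\Lambda\times\{1,\dots,8\}\times\{\pm\},\]
where the finite set $\Theta$ indexes all the copies that we have made. Let $\pi$ forget the last three coordinates. Define $F\colon(\Omega\times\Theta)\times B_j^n\to X$ as the barycenter over $\lambda$ of the values of $f$ at $(v,\lambda,1,-)$. By \eqref{eqBary}, $F$ is $12r\kappa$-Lipschitz in each coordinate.

Each of the four kinds of permutations contributes a quarter of the average defining $(\nabla f)^2$. This gives three bounds on root mean square distances.
\begin{itemize}
\item Across links, the values of $f$ are at distance at most $2\nabla f\le2\Delta$.
\item The points $(v,\lambda,1,-)$ form a sixteenth of all points. By \eqref{eqPoincare} and \eqref{eqBary}, the values of $f$ there are at distance at most $8\Delta$ from $F\circ\pi$.
\item Across chords, the values of $f$ are at distance at most $4\Delta$. Indeed, in an unbroken cloud we compare both $x$ and $x+I$ with a random point and use \eqref{eqPoincare}. So these clouds contribute at most $16\gamma_X(r)(\nabla f)^2$ to the mean square. By (G5), the broken ones contribute at most $\varepsilon r^2\kappa^2$.
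\end{itemize}
We get from $(v,\lambda,1,-)$ to $(\sigma_\lambda v,\lambda,1,-)$ along eight chords and eight links. Every chord and every link lies on exactly one of these paths. So the quantity $\cE$ of Lemma~\ref{lemPower} satisfies
\[\cE\le(2\cdot8+8\cdot4+8\cdot2)\Delta=64\Delta,\]
and likewise $d_2(f,F\circ\pi)\le56\Delta$. That lemma provides $i$ and $g$. Let $\Omega'=\Omega\times\Theta\times B_j^{n-1}$, where the $i$-th factor of $B_j^n$ is the one left out. Then $g$ and $\pi$ have all the properties claimed in (b).
\end{proof}

\section{The limit group and the main theorems}\label{secLimit}

For $k\ge0$ put
\[n_k=k+1,\qquad r_k=2^{14}n_k,\qquad\eta_k=2^{-10k},\qquad z_k=5r_k^2/\eta_{k+1},\qquad q_k=4^{r_k+1}.\]
Then $q_{k+1}^{n_k}$ divides $2^{r_k^2}$. Also $4z_{k+1}n_k\le z_kr_k$, because $z_{k+1}\le2^{12}z_k$. Put $\kappa_0=1$ and $\kappa_{k+1}=12r_k\kappa_k$, and define $\varepsilon_k$ by $\sqrt{\varepsilon_k}\,r_k\kappa_k=4^{-k}$.

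Fix $N$. By descending induction on $k\le N$ we construct an $\eta_k$-sparse sequence $B_{k,k},\dots,B_{k,N}$ of degree $q_k$ over a pair $(\Gamma_k,S_k)$ with $|S_k|\le2^{4z_k}$. For $k=N$ take a single point over the trivial group. For $k<N$ apply Proposition~\ref{propMain} with the parameters $\varepsilon_k,\eta_{k+1},r_k,n_k,z_k$, and put $B_{k,j}=B_{k+1,j}^+$ for $j>k$. Let $B_{k,k}$ be a single point; adding it does not affect sparsity. By part (a) of the proposition, the size of $B_{0,j}$ is bounded by a number $s_j$ that does not depend on $N$.

Let $G_N$ be the subgroup of $\Gamma_0$ generated by $S_0$. We mark it by a list of the elements of $S_0$ of length $2^{4z_0}$, with repetitions if necessary. The space of marked groups on a fixed number of generators is compact. We define $G$ as the limit of a convergent subsequence of $(G_N)$.

\begin{proof}[Proof of Main Theorem II]
Let $f\colon G\to X$ be $1$-Lipschitz, and fix $j$. Choose $N\ge j$ such that $G_N$ and $G$ have the same relations of length at most $4s_j$. The image in $\Gamma_0$ of a block of $B_{0,j}$ has a left translate in the ball of radius $s_j$ in $G_N$. So each block embeds isometrically into $G$. Composing these embeddings with $f$ gives a $1$-Lipschitz map $f_0\colon B_{0,j}\to X$, and $\nabla f_0\le1$.

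Repeated use of Proposition~\ref{propMain}(b) gives $\kappa_k$-Lipschitz maps $f_k\colon\Omega_k\times B_{k,j}\to X$ for $k\le j$, and maps $\pi_k$, such that
\[\nabla f_{k+1}\le\frac{400\Delta_k}{\sqrt{n_k}},\qquad d_2(f_k,f_{k+1}\circ\pi_k)\le400\Delta_k,\qquad\Delta_k=\sqrt{\gamma_X(r_k)}\,\nabla f_k+4^{-k}.\]
By hypothesis $\gamma_X(r_k)/n_k\to0$. So for all large $k$ we have
\[\nabla f_{k+1}\le\tfrac14\nabla f_k+400\cdot4^{-k}.\]
It follows that $\nabla f_k=O(2^{-k})$ and $\Delta_k=O(\sqrt{k+1}\,2^{-k})$, with constants depending only on $X$.

The maps $\pi_k$ preserve the uniform measures. Hence their composition $\pi$ satisfies
\[d_2(f_0,f_j\circ\pi)\le400\sum_{k<j}\Delta_k\le R/2\]
for a constant $R$ depending only on $X$.

Each fiber of $\pi$ has at least $2^j$ points and lies in one block, so it injects into $G$. The map $f_j\circ\pi$ is constant on fibers. On some fiber, the mean square distance of $f_0$ from this constant is at most $R^2/4$. Then $f_0$ maps at least three quarters of that fiber into a ball of radius $R$. So the preimage of this ball under $f$ has at least $2^{j-1}$ elements. Since $j$ was arbitrary, the theorem follows.
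\end{proof}

\begin{proof}[Proof of Main Theorem I]
The random walk $x\mapsto x+u\otimes u'$ on $\Lambda_r$ has eigenvalue $2^{-\rk A}$ on the character given by a matrix $A$. So Hilbert spaces satisfy \eqref{eqPoincare} with $\gamma=2$. Inequality \eqref{eqPoincare} passes to $\ell^2$-products by summation. By Proposition~\ref{propDim}, every space $X$ in the statement therefore has $\gamma_X(r)=o(r)$.

After rescaling $X$, a coarse embedding $G\to X$ would be $1$-Lipschitz. The preimages of the balls of radius $R$ would have uniformly bounded diameter, and hence uniformly bounded cardinality. This contradicts Main Theorem II.
\end{proof}

\end{document}
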